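\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\sgn}{\operatorname{sign}}

\title{Cycles in attractive spin systems with positive rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Can a lattice of noisy spins, with local interactions and no common clock, keep time forever? We construct a translation-invariant, finite-range spin system with strictly positive rates that has a time-periodic law. The system is attractive, so negative feedback is not needed. We also prove that in attractive systems such oscillations are never attracting and never robust.
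\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{spin system} is a Markov process on $\{-1,1\}^V$, with $V$ countable, whose generator has the form
\begin{equation}\label{eq:gen}
 Lf(\eta)=\sum_{x\in V}c(x,\eta)\,\bigl(f(\eta^x)-f(\eta)\bigr).
\end{equation}
Here $\eta^x$ is $\eta$ with the spin at $x$ reversed. The rates $c(x,\cdot)$ are assumed uniformly bounded, each depending on a bounded number of spins. Then (\ref{eq:gen}) defines a Feller semigroup $S(t)$ for which the local functions are a core (Liggett \cite{Liggett}). The maps $\mu\mapsto\mu S(t)$ form a continuous semiflow on the compact space of probability laws. Its equilibria are the stationary laws. A nonconstant periodic orbit is called a \emph{cycle}.

Three conditions will concern us. The system
\begin{itemize}
\item is \emph{homogeneous} if $V=\Z^d\times\{1,\dots,Q\}$, so that there are $Q$ spins at each lattice point, and the rates have finite range and are invariant under $\Z^d$;
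\item has \emph{positive rates} if $\inf_{x,\eta}c(x,\eta)>0$;
\item is \emph{attractive} if raising other spins never lowers the rate of a flip from $-1$ to $1$, and never raises the rate of a flip from $1$ to $-1$.
\end{itemize}
Attractive systems correspond to cooperative differential equations. They preserve the stochastic order, in which $\mu\succeq\mu'$ means that $\mu f\ge\mu'f$ for every increasing local $f$.

When $V$ is finite there are no cycles, because the spins are updated by independent Poisson clocks. It is an old question whether a homogeneous system with positive rates can have one. We show that it can, even when it is attractive.

\subsection{Statement of results}

The \emph{interaction graph} has an edge from $y$ to $x\ne y$ when $c(x,\cdot)$ depends on the spin at $y$.

\begin{theorem}\label{th:A}
For some $d$ and $Q$ there is a homogeneous attractive spin system with positive rates that has a cycle. Its interaction graph has no directed loops. Along the cycle, the expected value of a certain spin stays within $10^{-3}$ of $\frac14\sin\omega t$, for some $\omega>0$.
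\end{theorem}

The next two results show that every such example is fragile. They hold for arbitrary $V$ and do not require positive rates. Write $\mu^p$ for the law obtained from $\mu$ by setting each spin to $1$, independently, with probability $p$.

\begin{theorem}\label{th:B}
Let $\mu$ lie on a cycle of an attractive spin system, and let $0<p<1$. Then no limit point of $\mu^pS(t)$, as $t\to\infty$, belongs to the closed convex hull of the cycle.
\end{theorem}

For $a>0$, let $S_a$ be the semigroup obtained by multiplying the rates of all upward flips by $a$.

\begin{theorem}\label{th:C}
Fix an attractive spin system and a law $\mu$. For almost every $a>0$ and every local $f$, the total variation of $t\mapsto\mu S_a(t)f$ on $[1,T]$ is $O((\log T)^2)$ as $T\to\infty$. For such $a$ the orbit of $\mu$ does not approach a cycle.
\end{theorem}

\paragraph{Question}
\emph{Does Theorem \ref{th:A} hold with $d=3$, or with a cycle of translation-invariant laws?} Our proof gives neither. The dimension it produces is large, and we have not tried to estimate it.

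\subsection{Motivations}

Finite-range systems on $\Z$ have no cycles, by Mountford \cite{Mountford} and Ram\'{\i}rez \& Varadhan \cite{RV}. Physical arguments predict periodic phases above dimension two (Grinstein \emph{et al.}\ \cite{GMSB}), and Maes \& Shlosman \cite{MS} conjectured that a driven clock model on $\Z^3$ has them. The closest rigorous result is due to Jahnel \& K\"ulske \cite{JK}. They obtained cycles for nondegenerate systems with finitely many local states in $d\ge3$, using rates of infinite range. K\"oppl \& Jahnel \cite{KJ} treated $d=1,2$ with long-range rates. We know of no earlier homogeneous example with positive rates, attractive or not. Theorem \ref{th:A} settles the existence question, though not the conjecture about the particular model in \cite{MS}.

A second motivation is the rule of R.~Thomas \cite{Thomas} that sustained oscillation needs a negative feedback loop. Angeli, Hirsch \& Sontag \cite{AHS} proved it for attracting sets of differential equations. They decompose a system without negative loops into a cascade of cooperative systems, treat the base by perturbing from above, and continue inductively in the fibre over an equilibrium. Theorems \ref{th:B} and \ref{th:C} are forms of the rule for attractive spin systems. Theorem \ref{th:A} shows that the rule fails if stability is not required.

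\subsection{Structure of proofs}

The proof of Theorem \ref{th:A} constructs a cascade, which resembles those of \cite{AHS} in having a base and fibres.
\begin{itemize}
\item The system is a cascade whose base is a noisy memory with many equilibria. Over a suitable equilibrium, the fibre system runs any prescribed network of monotone gates, with rare faults (Section \ref{sec:casc}).
\item The network we prescribe is itself a cascade, with infinitely many stages and hence no base (Section \ref{sec:graphs}). Stage $k$ turns independent signals of period $2P_k$ into a signal of period $P_k$.
\item We drive stage $K$ periodically and argue by induction down to stage $1$ (Section \ref{sec:mon}). Letting $K\to\infty$ removes the drive.
\end{itemize}

There are two difficulties. First, errors in a signal tend to grow from stage to stage. We therefore cancel them exactly, using the fact that the mean signals a stage can produce form a convex, shift-invariant set. Second, independent inputs call for a tree, and a regular tree does not fit in $\Z^d$. We stretch its edges into error-correcting wires. A long wire must be wide, which increases the branching, so long wires are used only rarely.

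Theorems \ref{th:B} and \ref{th:C} use perturbation from above, in the initial law and in the rates respectively.

\subsection{Clock systems}

Our example has the following form. Fix $0<\theta<\frac12$. Each site has a \emph{rule}, which is an increasing $\{-1,1\}$-valued function of finitely many other spins, and an independent Poisson clock of rate one on $\R$. Each ring is independently marked $1$ with probability $\theta$, marked $-1$ with probability $\theta$, or left unmarked. At a marked ring the spin takes the value of the mark, and at an unmarked ring the value of its rule. Such a \emph{clock system} is attractive, and all its rates are at least $\theta$.

Suppose the sites are arranged in layers, and each rule reads only the next higher layer. If the spins in one layer are prescribed for all $t\in\R$, then all lower layers are determined for all $t\in\R$: the value of a spin is computed at the last ring of its clock.

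\section{Cascades}\label{sec:casc}

We use the following case of Toom's stability theorem \cite{Toom}.

\begin{quote}
Let $\psi$ be a monotone cellular automaton on $\{0,1\}^{\Z^3}$ that takes every configuration with finitely many ones to zero in finitely many steps. For each $\delta>0$ there is $p>0$ with the following property. Suppose $X_0=0$ and $X_{j+1}=\max(\psi(X_j),Y_{j+1})$, where $\PP(Y=1\text{ on }B)\le p^{|B|}$ for every finite space-time set $B$. Then $\PP(X_j(y)=1)\le\delta$ for all $j$ and $y$.
\end{quote}

The \emph{memory} is the clock system on $\Z\times\Z^2$ whose rule at $(m,z)$ is the majority of the spins at $(m+1,z)$, $(m+1,z+e_1)$ and $(m+1,z+e_2)$.

\begin{lemma}\label{th:mem}
Let $\delta>0$. For small $\theta$ the memory has a time-stationary solution on $\R$, determined at each time by the past marked clocks, in which each spin equals $1$ with probability at least $1-\delta$. The same holds with $-1$ in place of $1$.
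\end{lemma}

\begin{proof}
Hold the layers $m\ge m_0$ at $1$. The resulting solutions decrease as $m_0\to\infty$, and their limit is a stationary solution determined by the past. It suffices to prove the estimate uniformly in $m_0$.

Put $J_i=[ib,(i+1)b]$, where $b>0$. Call $(m,z,i)$ defective if the clock at $(m,z)$ has no ring in $J_{i-1}$, or has a marked ring in $J_{i-1}\cup J_i$. These events are independent when $i$ has fixed parity. So a finite set $B$ is entirely defective with probability at most $(e^{-b}+4b\theta)^{|B|/2}$.

Define $\psi(X)(z,i)$ as the majority, over $z'\in\{z,z+e_1,z+e_2\}$, of $\max(X(z',i),X(z',i-1))$. The projection of this automaton to $\Z^2$ is dominated by the north-east-center majority rule, which erases finite sets. Let $Y_j$ indicate the defects in layer $m_0-j$. By induction on $j$, if the spin at $(m_0-j,z)$ equals $-1$ at some time in $J_i$, then $X_j(z,i)=1$. Choose $b$ large, then $\theta$ small, and apply Toom's theorem. The last assertion follows by symmetry.
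\end{proof}

Fix integers $D,R\ge1$. Put
\[
 \LL=\Z\times\Z^D,\qquad N=\{1\}\times\{-R,\dots,R\}^D,
\]
and call the first coordinate in $\LL$ the \emph{height}. Let $\mathcal G$ be the finite set of increasing functions $\{-1,1\}^N\to\{-1,1\}$. We define a clock system with $1+|\mathcal G|$ spins at each $(x,w)\in\LL\times\Z^3$.
\begin{itemize}
\item For each $x\in\LL$ and $g\in\mathcal G$, the spins $\xi_g(x,w)$, $w\in\Z^3$, form a separate copy of the memory. Together these copies are the \emph{base}.
\item The \emph{signal} spin $\sigma(x,w)$ has the rule
\begin{equation}\label{eq:rule}
 \max_{g\in\mathcal G}\ \min\Bigl(\xi_g(x,w),\ g\bigl((\sigma(x+y,w))_{y\in N}\bigr)\Bigr).
\end{equation}
\end{itemize}
This system is homogeneous with $d=D+4$, attractive, and has positive rates. Its interaction graph has no directed loops.

A \emph{network} in $\LL$ is a set $G\subset\LL$ together with, for each $x\in G$, a set of \emph{inputs} in $G\cap(x+N)$ and a \emph{gate} $g_x\in\mathcal G$ that depends only on them. Given a network, let $\xi_g(x,\cdot)$ be the solution of Lemma \ref{th:mem} with intended value $1$ if $x\in G$ and $g=g_x$, and with intended value $-1$ otherwise.

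The \emph{fibre system} consists of the signal spins with $w=0$. A ring of the signal clock at $(x,0)$ is \emph{faulty} if it is marked, or if some $\xi_g(x,0)$ then differs from its intended value. Otherwise it is \emph{sound}. The \emph{data at $x$} are this marked clock and the processes $\xi_g(x,0)$.

\begin{proposition}\label{th:fibre}
Given $D$, $R$ and $\eps>0$, there is $\theta>0$ such that for every network:
\begin{description}
\item[(a)] the data at different sites are independent, and are stationary in time;
\item[(b)] given the ring times of the signal clocks, each ring is faulty with probability at most $\eps$;
\item[(c)] a sound ring at $x$ applies $g_x$ if $x\in G$, and sets the spin to $-1$ if $x\notin G$.
\end{description}
\end{proposition}

\begin{proof}
Different sites use different copies of the memory, which gives (a). The probability in (b) is at most $2\theta+|\mathcal G|\delta$. Part (c) follows from (\ref{eq:rule}).
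\end{proof}

\section{Graphs}\label{sec:graphs}

We first define the network as an abstract graph. Its basic gate is
\begin{equation}\label{eq:gate}
 \Gamma(y)=\max_{a\in\{0,1\}}\ \min_{b\in\{0,1\}}\ y_{ab}.
\end{equation}
Write $v_q(m)$ for the largest $j$ such that $q^j$ divides $m$.

For $\nu\ge0$ put $\ell=2^{2^\nu}$. Consider the pairs $(r,z)$, where $0\le r\le\ell$ and $z$ is a word of $\nu+1$ \emph{digits}, each digit being a pair $(a,b)\in\{0,1\}^2$. For $r<\ell$, the inputs of $(r,z)$ are the four vertices $(r+1,z')$ such that $z'$ agrees with $z$ outside digit number
\[
 j(r)=1+\min\bigl(v_4(r+1),\nu\bigr).
\]
They are indexed by the value $(a,b)$ of that digit, and the gate is $\Gamma$. The \emph{wire} $W_\nu$ consists of the \emph{sink} $(0,0)$ and all vertices reached from it by passing repeatedly to inputs. Its vertices with $r=\ell$ are its \emph{sources}.

Fix an odd integer $n$. The graph $G$ is built in stages $k=1,2,\dots$. The wires of stage $k$ are copies of $W_{v_2(k)}$, so their length is
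\begin{equation}\label{eq:ell}
 \ell_k=2^{2^{v_2(k)}}\le2^k .
\end{equation}
Stage $1$ is a single wire, with sink $o$. Every source of stage $k$ has $4n$ inputs, each of which is the sink of a new wire of stage $k+1$. These inputs are divided into four groups $I_{ab}$ of size $n$. The gate at the source is $\Gamma$ applied to the majorities of the four groups.

Define heights by $h(o)=0$ and $h(x')=h(x)+1$ when $x'$ is an input of $x$. All sinks of one stage have the same height. For a sink $v$, let $G(v)$ consist of $v$ and all vertices reached from it through inputs. A \emph{slab} is the subgraph induced on an interval of heights. Connectedness refers to undirected edges.

\begin{lemma}\label{th:growth}
There is an integer $C$, depending only on $n$, such that every component of a slab of $\rho\ge2$ consecutive heights has at most $\rho^C$ vertices.
\end{lemma}

\begin{proof}
Edges between different wires are cut edges. Hence a component meets each wire in a connected set, and the wires it meets form a tree with a single wire of lowest stage.

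Among $\rho$ consecutive values of $r$, at most one has $4^{j(r)-1}>\rho$. So at most $\log_4\rho+2$ digits vary in the part of the component lying in one wire, and that part has at most $16\rho^2$ vertices.

Put $\Lambda=\log_2\rho$. Each stage $k$ strictly between the lowest and highest stages met has $\ell_k\le\rho$, that is, $2^{v_2(k)}\le\Lambda$. These $k$ form an interval containing no multiple of the least power of two above $\Lambda$. There are therefore fewer than $2\Lambda$ of them, and
\[
 \sum_k v_2(k)\le\sum_{1\le i\le\log_2\Lambda}(2\Lambda\,2^{-i}+1)\le3\Lambda .
\]
A wire of stage $k$ is fed by at most $16n\cdot4^{v_2(k)}$ wires. So in each of at most $2\Lambda+2$ stages the component meets at most $16\rho^2\cdot4n\cdot(16n)^{2\Lambda}4^{3\Lambda}$ wires. This bound is polynomial in $\rho$.
\end{proof}

\subsection{Graphs and lattices}

For distinct vertices $x,x'$ of the same height $h$, let $\Delta(x,x')\ge1$ be the least integer $\Delta$ such that they are connected in the slab $[h-\Delta,h+\Delta]$. All norms below are sup norms. The next proof adapts Assouad's multiscale embedding \cite{Assouad}.

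\begin{proposition}\label{th:embed}
There are $D$, $R$, $c_0>0$ and a map $F\colon G\to\Z^D$ such that $\|F(x)-F(x')\|\le R$ for adjacent $x,x'$, and
\[
 \|F(x)-F(x')\|\ge c_0\,\Delta(x,x')^{1/8}
\]
for distinct $x,x'$ of the same height.
\end{proposition}

\begin{proof}
Put $s_m=2^{2^m}$ for $m\ge0$. For $i\in\Z$, let $\Sigma_{m,i}$ and $\Sigma^+_{m,i}$ be the slabs $|h-is_m|\le s_m$ and $|h-is_m|\le3s_{m+1}$. A component of $\Sigma^+_{m,i}$ has at most $(7s_m^2)^C\le s_m^{5C}$ vertices. The cube $[0,1]^{20C}$ contains that many points at mutual distance at least $s_m^{-1/4}$. Label each component of $\Sigma_{m,i}$ by one of these points, using distinct labels within each component of $\Sigma^+_{m,i}$. Let $\kappa_{m,i}(x)$ be the label of the component of $x$, and set
\[
 F_{m,i}(x)=s_m^{1/2}\Bigl(1-\frac{|h(x)-is_m|}{s_m}\Bigr)\kappa_{m,i}(x)
 \quad\text{on }\Sigma_{m,i},
\]
with $F_{m,i}=0$ elsewhere. Along an edge, for each $m$, at most two of these functions change, each by at most $s_m^{-1/2}$.

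Define $F^0\colon G\to(\R^{20C})^6$ by summing $F_{m,i}-F_{m,i}(o)$ over each class $(m\bmod3,\ i\bmod2)$. The sums converge, and $F^0$ has bounded increments along edges.

Suppose $x,x'$ have height $h$ and $2s_m<\Delta\le2s_{m+1}$, where $\Delta=\Delta(x,x')$. Choose $i$ with $|h-is_m|\le s_m/2$. The two vertices are connected in $\Sigma^+_{m,i}$ but not in $\Sigma_{m,i}$, so
\[
 \|F_{m,i}(x)-F_{m,i}(x')\|\ge\tfrac12s_m^{1/4}.
\]
In the same class, each scale $m'$ has at most one term that is nonzero at height $h$. The scales $m'\le m-3$ contribute $O(s_m^{1/16})$ to the difference. A scale $m'\ge m+3$ contributes only if its slab fails to contain $[h-\Delta,h+\Delta]$, and it then contributes at most $\Delta s_{m'}^{-1/2}$. These terms sum to $O(1)$, since $s_{m+3}^{1/2}=s_m^4$.

Rounding $F^0$ to integers therefore gives the lower bound whenever $\Delta$ exceeds some $\Delta_0$. Being connected in the slab $[h-\Delta_0,h+\Delta_0]$ is an equivalence relation on the vertices of height $h$, with classes of bounded size. Number the members of each class and append this number as one more coordinate. After decreasing $c_0$, the bound holds for all pairs.
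\end{proof}

From now on we identify $x\in G$ with $(h(x),F(x))$, which makes $G$ a network in $\LL$.

\subsection{Leaks}

A faulty ring may read spins that are not among its inputs. We show that this seldom couples different branches.

For a sink $v$, let $U(v)$ be the set of sites of height $h(v)+r$, $r\ge0$, whose distance from the part of $G(v)$ at that height is less than $\frac12c_0(r+1)^{1/8}$. If $v'\in G(v)$ is a sink, then $U(v')\subset U(v)$.

If $v\ne v'$ are sinks of the same stage, every path from $G(v)$ to $G(v')$ descends below height $h(v)$. Their vertices at height $h(v)+r$ thus have $\Delta\ge r+1$, and Proposition \ref{th:embed} gives
\begin{equation}\label{eq:disj}
 U(v)\cap U(v')=\varnothing,\qquad U(v)\cap G=G(v).
\end{equation}

An \emph{influence path} proceeds from $(x,t)$ as follows. Let $t'\le t$ be the last ring at $x$. If it is faulty, the path may go to $(x',t')$ for any $x'\in x+N$. If it is sound, $x'$ must be an input of $x$; in that case the path stops if $x\notin G$. There is a \emph{leak} at $(v,t)$ if some influence path from $(v,t)$ leaves $U(v)$. This event depends only on the data in $U(v)$.

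\begin{lemma}\label{th:leak}
The probability of a leak at $(v,t)$ tends to zero with $\eps$, uniformly in $v$ and $t$.
\end{lemma}

\begin{proof}
Put $A=|N|$. Along a given sequence of $r$ sites starting at $v$, with steps in $N$, the successive backward waiting times for a ring are independent standard exponentials. The probability that they sum to more than $C_1r$, for some $r\ge1$ and some sequence, is at most $\sum_{r\ge1}(2Ae^{-C_1/2})^r$. This is as small as we please for large $C_1$, and we exclude this event.

Follow a leaking path until it first leaves $U(v)$. Let $x$ be its last site in $G(v)$, of height $h(v)+r$, and suppose it leaves $U(v)$ after $m\ge1$ further steps. All $m$ steps use faulty rings. Indeed, a sound ring at $x$ would lead into $G(v)$, and by (\ref{eq:disj}) a sound ring at a later site would stop the path.

Following inputs from $x$ for $m$ steps shows that the exit site is within $2Rm$ of a point of $G(v)$ of the same height. Hence
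\[
 m\ge m(r):=\bigl\lceil c_0(r+1)^{1/8}/(4R)\bigr\rceil .
\]
By Lemma \ref{th:growth} there are at most $(r+2)^C$ choices for $x$. The ring used at $x$ lies in $[t-C_1(r+1),t]$. By Proposition \ref{th:fibre}, the expected number of such rings that begin a chain of $m(r)$ faulty rings is at most
\[
 \sum_{r\ge0}(r+2)^C\,C_1(r+1)\,(A\eps)^{m(r)} .
\]
This tends to zero with $\eps$, by dominated convergence.
\end{proof}

\section{Monotone dynamics}\label{sec:mon}

We analyze a wire $W_\nu$ through a game. A \emph{cell} is a triple $(r,z,i)$, where $(r,z)$ is a vertex and $i\in\Z$ will index a time interval. From this cell, Player chooses a bit $a$. Opponent then chooses a bit $b$ and $i'\in\{i,i-1\}$. The next cell is $(r+1,z',i')$, where $z'$ is $z$ with digit $j(r)$ replaced by $(a,b)$. Play starts at $(0,0,0)$. Put $\eps_0=2^{-44}$.

\begin{proposition}\label{th:wire}
Let some cells be declared defective at random, independently for different vertices, with arbitrary dependence on $i$. Suppose each cell with $-\ell\le i\le0$ is defective with probability at most $\eps_0$. Then, with probability at least $0.99$, Player has a strategy that avoids all defective cells in layers $0,\dots,\ell$.
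\end{proposition}

\begin{proof}
Both players see the defects. Continue the game beyond layer $\ell$, with no defects there, and consider only cells reachable from the start.

A \emph{$j$-block} is an interval of layers $[m4^j,(m+1)4^j-1]$. Moves inside it alter only digits $1,\dots,j$. A cell $c$ in its first layer is \emph{$j$-alive} if Player can avoid defects from $c$ to the end of the block.

Let $B_j(c,a)$ be the following event: $c$ is $j$-alive, but Player, when obliged to play $a$ on leaving the block, cannot avoid defects through this $j$-block and the next. If $c$ is $j$-alive and $B_j(c,a)$ fails, Player can safely reach a $j$-alive cell of the next block, playing $a$ on entering it.

Put $p_j=\sup_{c,a}\PP(B_j(c,a))$. Then $p_0\le4\eps_0$. We claim that
\begin{equation}\label{eq:rec}
 p_{j+1}\le2^{23+8j}p_j^2\qquad(0\le j<\nu).
\end{equation}

Fix an event $B_{j+1}(c,a_*)$, and number the eight $j$-blocks involved $0,\dots,7$. The move from block $m$ to block $m+1$ alters digit $j+1$, except for $m=3$, where it alters a higher digit and Player must play $a_*$. At most $2^{10+4j}$ cells in the first layers of these blocks are reachable from $c$: there are $8$ layers, $4^{j+2}$ words and $8\cdot4^j$ values of $i$. Let $c'$ range over these cells, and define four events.
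\begin{itemize}
\item For $m\in\{0,2\}$, $Z_m$ is the event that $B_j(c',a)$ occurs for some $a$ and some $c'$ in block $m$.
\item For $a\in\{0,1\}$, $E_a$ is the event that $B_j(c',a_m)$ occurs for some $1\le m\le6$ and some $c'$ in block $m$ whose digit $j+1$ has first bit $a$. Here $a_3=a_*$, and $a_m=a$ for $m\ne3$.
\end{itemize}
The events $Z_0,Z_2$ involve disjoint layers, so they are independent. The event $E_a$ involves only vertices whose digit $j+1$ has first bit $a$, so $E_0,E_1$ are independent.

Suppose that $c$ is $(j+1)$-alive, that some $Z_m$ fails, and that some $E_a$ fails. Player follows a surviving strategy up to the first layer of block $m$, where the cell is $j$-alive. Since $Z_m$ fails, Player can reach a $j$-alive cell of block $m+1$ whose digit $j+1$ has first bit $a$. Since $E_a$ fails, Player can continue through block $7$, playing $a_*$ when required. Thus
\[
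 B_{j+1}(c,a_*)\subset(Z_0\cap Z_2)\cup(E_0\cap E_1).
\]
The right side has probability at most $5(2^{10+4j}p_j)^2$, which proves (\ref{eq:rec}).

Put $q_j=2^{31+8j}p_j$. Then $q_0\le2^{-11}$ and $q_{j+1}\le q_j^2$ for $j<\nu$. The starting cell fails to be $0$-alive with probability at most $\eps_0$. If it is $j$-alive but not $(j+1)$-alive, where $j<\nu$, then $B_j(c',0)$ occurs for some $c'$ in the first three $j$-blocks. This has probability at most $q_j$.

Finally, if the starting cell is $\nu$-alive and Player still loses, then $B_\nu(c',0)$ occurs for one of at most $(\ell+1)^24^{\nu+1}$ cells. This has probability at most $\ell^2q_\nu\le(4q_0)^{2^\nu}$. The total is at most $\eps_0+2^{-10}+2^{-9}<0.01$.
\end{proof}

We now fix the constants, in the following order. Put $\gamma=10^{-3}$. Choose $\tau$, and then an odd $n$, so that
\[
 e^{-\tau}\le\frac{\eps_0}2,\qquad 2\tau\cdot\frac{256}{\gamma^2n}\le\frac{\eps_0}4 .
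\]
This determines $G$, and Proposition \ref{th:embed} provides $D$ and $R$. Choose $\eps$ so that $2\tau\eps\le\eps_0/4$ and leaks have probability at most $\gamma/16$. Take $\theta$ from Proposition \ref{th:fibre}. Finally put
\[
 P_k=1000\cdot2^k\tau,\qquad\omega_k=2\pi/P_k,\qquad\chi_k(t)=\sgn\sin\omega_kt .
\]

Fix $K\ge1$, and let $H$ be the height of the sinks of stage $K$. Let $v$ be a sink of stage $k\le K$. A \emph{control} for $v$ assigns a $P_K$-periodic step function $\R\to\{-1,1\}$ to each vertex of $G(v)$ of height $H$. It may be random, but must be independent of all the clocks and marks.

A control determines a process $\sigma^v$ as follows. The controlled spins follow the control. The other spins of height $H$, and all spins outside $U(v)$, are held at $-1$. The spins of $U(v)$ below height $H$ follow the fibre system. Tracing influence paths gives:
\begin{equation}\label{eq:agree}
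\parbox{0.8\textwidth}{If there is no leak at $(v,t)$, then every process that follows the fibre system in $U(v)$ below height $H$, and agrees with $\sigma^v$ in $U(v)$ at height $H$, equals $\sigma^v$ at $(v,t)$.}
\end{equation}

Let $\mathcal M(v)$ be the set of functions $t\mapsto\EE\,\sigma^v(v,t)$ obtained from all controls. They are $P_K$-periodic. Since a control may be chosen at random, $\mathcal M(v)$ is convex. Since the data are stationary and a control may be shifted by a random time, $\mathcal M(v)$ is closed under convolution with probability measures. Write $\langle\cdot\rangle$ for the average over $[0,P_K]$.

\begin{lemma}\label{th:filter}
Suppose $\mathcal M(v)$ contains functions $m,m_+,m_-$ with $\langle|m-\chi_k|\rangle\le0.1$ and $\pm\langle m_\pm\rangle\ge\frac12$. Then it contains the constants $\pm\frac14$ and all the functions $\frac14\sin(\omega_kt+\phi)$.
\end{lemma}

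\begin{proof}
Uniform shifts of $m_\pm$ and convexity give all constants in $[-\frac12,\frac12]$. Put $\hat m=\langle m(t)e^{-i\omega_kt}\rangle$. Then $|\langle m\rangle|\le0.1$ and $|\hat m|\ge2/\pi-0.1>\frac12$. Shifting by a time $s\in[0,P_K]$ with density $(1+\cos(\omega_ks-\phi))/P_K$ turns $m$ into
\[
 \langle m\rangle+\operatorname{Re}\bigl(\hat m\,e^{i(\omega_kt+\phi)}\bigr).
\]
Averaging this with the constant $-\langle m\rangle$ gives a pure sinusoid, of arbitrary phase and of amplitude more than $\frac14$. A convex combination with $0$ has amplitude exactly $\frac14$.
\end{proof}

\begin{proposition}\label{th:induct}
For every sink $v$ of stage $k\le K$, the set $\mathcal M(v)$ contains $\pm\frac14$ and all the functions $\frac14\sin(\omega_kt+\phi)$.
\end{proposition}

\begin{proof}
For $k=K$ the spin at $v$ is itself controlled, and Lemma \ref{th:filter} applies. Let $k<K$, and assume the result for stage $k+1$.

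\smallskip
\emph{Step (i): the sources.} Give independent controls to all the inputs $v'$ of all the sources of the wire of $v$. Choose them so that in the groups $I_{00},I_{01},I_{10},I_{11}$ the means of $\sigma^{v'}(v',t)$ are respectively
\[
 \tfrac14\sin\omega_{k+1}t,\quad\tfrac14\cos\omega_{k+1}t,\quad
 -\tfrac14\sin\omega_{k+1}t,\quad-\tfrac14\cos\omega_{k+1}t .
\]
Together they form a control for $v$. Call $t$ \emph{regular} if $|\sin\omega_kt|\ge2\gamma$. Since $\omega_k=2\omega_{k+1}$, at a regular time all four means have modulus at least $\gamma/4$, and $\Gamma$ applied to their signs equals $\chi_k(t)$.

For regular $t$, put $Y_{v'}(t)=1$ if there is no leak at $(v',t)$ and $\sigma^{v'}(v',t)$ has the sign of its mean. Otherwise put $Y_{v'}(t)=-1$. The processes $Y_{v'}$ are independent by (\ref{eq:disj}), and
\[
 \EE\,Y_{v'}(t)\ge\gamma/4-2\cdot\gamma/16=\gamma/8 .
\]
Say that a source is \emph{misled} at time $t$ if $\sum Y_{v'}(t)\le0$ over one of its four groups. By Chebyshev's inequality this has probability at most $256/(\gamma^2n)$. If it is not misled, then by (\ref{eq:agree}) its gate has the value $\chi_k(t)$ in the process $\sigma^v$.

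\smallskip
\emph{Step (ii): the wire.} Fix $t_0$ such that all times in $[t_0-(\ell_k+1)\tau,\,t_0+\tau]$ are regular. On this interval $\chi_k$ has a constant value $\chi$. Put $J_i=[t_0+i\tau,\,t_0+(i+1)\tau]$. For a vertex $x$ of the wire and $-\ell_k\le i\le0$, declare the cell $(x,i)$ defective if
\begin{itemize}
\item $x$ has no ring in $J_{i-1}$, or
\item $x$ has a faulty ring in $J_{i-1}\cup J_i$, or
\item $x$ is a source and is misled at one of its rings in $J_{i-1}\cup J_i$.
\end{itemize}
The regions $U(v')$ are disjoint and lie above the wire. So defects are independent for different $x$, and a source's clock is independent of the times at which it is misled. A cell is defective with probability at most
\[
 e^{-\tau}+2\tau\eps+2\tau\cdot256/(\gamma^2n)\le\eps_0 .
\]

Call $(x,i)$ \emph{wrong} if $\sigma^v(x,t)\ne\chi$ for some $t\in J_i$. A wrong cell at a source is defective, by Step (i). At any other wrong, nondefective cell, the gate $\Gamma$ took the value $-\chi$ at some ring in $J_{i-1}\cup J_i$.

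If $\chi=1$, it follows from (\ref{eq:gate}) that for every $a$ there is $b$ such that the input $(a,b)$ differed from $\chi$ at that ring. If $\chi=-1$, the same holds with the two bits interchanged, and we interchange them in the game. Hence, if the starting cell is wrong, Opponent can stay on wrong cells until a defective one is met. Proposition \ref{th:wire} yields
\[
 \PP\bigl(\sigma^v(v,t_0)\ne\chi_k(t_0)\bigr)\le0.01 .
\]

\smallskip
\emph{Step (iii): filtering.} By (\ref{eq:ell}), the times $t_0$ excluded in Step (ii) have density at most
\[
 2\gamma+2(\ell_k+2)\tau/P_k\le0.006 .
\]
So $m(t)=\EE\,\sigma^v(v,t)$ satisfies $\langle|m-\chi_k|\rangle\le0.1$. Next give all inputs the constant mean $\frac14$, or all the constant mean $-\frac14$. Steps (i) and (ii) then apply at all times, and produce $m_\pm\in\mathcal M(v)$ with $\pm m_\pm\ge0.98$. Lemma \ref{th:filter} completes the induction.
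\end{proof}

\section{Proofs of the main theorems}

\paragraph{Proof of Theorem \ref{th:A}}
Take the system of Section \ref{sec:casc}, with the constants fixed in Section \ref{sec:mon}. It does not depend on $K$. We have to produce a cycle.

For each $K$, Proposition \ref{th:induct} gives a control for $o$ with mean $\frac14\sin\omega_1t$. Define a process on the whole system as follows. The base is the stationary solution that encodes $G$. The signal spins with $w=0$ at the vertices of $G$ of height $H$ follow the control. All other signal spins of height at least $H$ equal $-1$, and all lower signal spins follow their clocks and rules.

The law of this process at time $t$ is $P_K$-periodic. Average it over the $2^{K-1}$ time shifts by multiples of $P_1$, and call the result $\mu^K_t$. It is $P_1$-periodic. By (\ref{eq:agree}) and the bound on leaks,
\begin{equation}\label{eq:root}
 \bigl|\mu^K_t(\sigma(o,0))-\tfrac14\sin\omega_1t\bigr|\le\gamma/8 .
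\end{equation}

Let $f$ be local. Since $H\to\infty$ with $K$, for large $K$ every spin on which $f$ depends follows its clock and rule. The configuration at time $t$ is determined by the control and the past marked clocks. Therefore
\begin{equation}\label{eq:forward}
 \mu^K_tf-\mu^K_sf=\int_s^t\mu^K_r(Lf)\,dr\qquad(s\le t).
\end{equation}
In particular the functions $t\mapsto\mu^K_tf$ are uniformly Lipschitz for large $K$. By a diagonal argument, a subsequence of $\mu^K_t$ converges weakly for every $t$. The limit $\mu_t$ is weakly continuous and $P_1$-periodic, and satisfies (\ref{eq:root}) and (\ref{eq:forward}).

As local functions are a core, (\ref{eq:forward}) holds for $\mu_t$ on the whole domain of the generator. For $f$ in that domain, $s\mapsto\mu_s(S(t-s)f)$ has derivative zero, so $\mu_t=\mu_0S(t)$. By (\ref{eq:root}) this periodic orbit is not constant. \qed

\paragraph{Proof of Theorem \ref{th:B}}
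Let $M$ bound the rates, and choose $b>0$ with $1-e^{-Mb}=p$. The process can be built so that a spin flips only when its own Poisson clock of rate $M$ rings. These clocks are independent of each other and of the initial configuration. Hence $\mu^p\succeq\mu S(s)$ for $0\le s\le b$, and by attractiveness
\[
 \mu^pS(t)\succeq\mu S(t+s)\qquad(t\ge0,\ 0\le s\le b).
\]

Let $P$ be the period. Choose an increasing local $f$ for which $m(t)=\mu S(t)f$ is not constant. Let $\lambda$ be a limit point of $\mu^pS(t)$. Passing to a subsequence of times that converges modulo $P$, we find $t_*\ge0$ with
\[
 \lambda S(t)f\ge m(t_*+t+s)\qquad(t\ge0,\ 0\le s\le b).
\]

If $\lambda$ were in the closed convex hull of the cycle, then $\lambda S(t)f$ and $m$ would have the same integral over $[0,P]$. Equality would then hold above for all $t\in[0,P]$ and $s\in[0,b]$. This would make $m$ constant, a contradiction. \qed

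\paragraph{Proof of Theorem \ref{th:C}}
Countably many increasing local functions span all local functions, so it suffices to treat one increasing $f$. Let $\Psi(\alpha,\beta)$ be the expectation of $f$ at time $1$, starting from $\mu$, when upward rates are multiplied by $\alpha$ and downward rates by $\beta$. By the basic coupling \cite[Chapter III]{Liggett}, $\Psi$ increases with $\alpha$ and decreases with $\beta$.

Rescaling time gives $m_a(t):=\mu S_a(t)f=\Psi(at,t)$. Thus, for $0<t<t'$,
\[
 \bigl(m_a(t')-m_a(t)\bigr)^+\le\Psi(at',t)-\Psi(at,t).
\]
In the variable $\log a$, the right side is the difference between a bounded increasing function and its translate by $\log(t'/t)$. Its integral against $da/a$ is therefore at most $\osc(f)\log(t'/t)$.

Let $V_a(T)$ be the positive variation of $m_a$ on $[1,T]$. Summing over refining partitions gives
\[
 \int_0^\infty V_a(T)\,\frac{da}a\le\osc(f)\log T .
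\]
With $T_j=\exp(2^j)$, the series $\sum_j4^{-j}V_a(T_j)$ has finite integral. So $V_a(T)=O((\log T)^2)$ for almost every $a$. The total variation is at most $2V_a(T)+\osc(f)$.

If the orbit approached a cycle of period $P$, continuity of the semiflow would give a local $f$ whose expectation varies by a fixed amount on every late interval of length $P$. Its variation would then grow at least linearly. \qed

\section{Appendix: Notes on reliable devices made of noisy parts}

Restoring a signal by redundancy and voting goes back to von Neumann \cite{vN}. Toom \cite{Toom} showed that a homogeneous lattice can store a bit in this way. G\'acs \& Reif \cite{GR} ran his rule in spare dimensions to protect a computation carried out in the others, and our base borrows that arrangement.

The wires are related to the hierarchical memory of Cirel'son \cite{Cirelson}. The recursion (\ref{eq:rec}), in which one failure requires two independent failures at the previous scale, is of the kind used by Bramson \& Gray \cite{BG} and G\'acs \cite{Gacs}. The gate that doubles frequency is the familiar two-rail circuit for testing equality of two bits. General lattice embeddings for graphs of polynomial growth are due to Krauthgamer \& Lee \cite{KL} and Bernshteyn \& Yu \cite{BY}; the height function allows the short direct proof of Proposition \ref{th:embed}.

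In discrete time, a reliable memory already gives a cycle: one reverses the stored bit at every step. In continuous time, error correction preserves the value of a signal but not the moment of its arrival. Restoring that moment is the purpose of Lemma \ref{th:filter} and of the averaging at the sources.

For cooperative differential equations, the absence of attracting cycles is due to Hirsch \cite{Hirsch} and Hadeler \& Glas \cite{HG}, while Smale's construction \cite{Smale} shows that unstable cycles exist. Theorems \ref{th:A} and \ref{th:B} establish the same pair of facts for noisy lattices.

\end{document}
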